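\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\Zb}{\underline{Z}}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arccot}{arccot}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\title[Catenoidal neck pinches]{Existence and classification of catenoidal neck pinches for the vanishing mean curvature flow in Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study timelike hypersurfaces with vanishing mean curvature in $\R^{1+3}$ that have the rotation and reflection symmetries of the catenoid. We prove that smooth data can become singular in finite time by concentration of a catenoidal neck, and we classify the rates. If the neck radius $\lambda(t)$ of a smooth solution tends to zero at time $T$ with speed below an absolute constant, then the rescaled necks converge to the catenoid. With $\tau=T-t$, either
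\[ \lambda\sim 4e^{-2}\tau e^{-\sqrt{2|\log\tau|}},\qquad\mbox{or}\qquad \lambda\sim c\,\tau^k|\log \tau|^{-\frac{k}{k-1}} \]
for an integer $k\geq2$, or $\lambda$ vanishes to infinite order. Each of these cases occurs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Timelike hypersurfaces of Minkowski space with vanishing mean curvature describe the motion of relativistic membranes. Every minimal surface in $\R^3$ is a static solution of this quasilinear wave equation. The basic nonflat example is the catenoid, given in cylindrical coordinates by $r=\langle y\rangle:=\sqrt{1+y^2}$, $z=\arsinh y$. Its rotationally symmetric perturbations are governed at the linear level by
\begin{equation}\label{eq:lin}
\partial_t^2\psi-\partial_y^2\psi+V(y)\psi=0,\qquad V(y)=-\frac{6+y^2}{4\langle y\rangle^4}.
\end{equation}
Donninger and Krieger \cite{DK} developed the decay theory for potentials with this critical tail $-\frac14y^{-2}$, and it led to the codimension one stability of the catenoid \cite{DKSW}. In that theorem the size of the catenoid does not change. The equation is invariant under scaling, however, and so one may ask whether a catenoidal neck can shrink to a point in finite time, and if so, how fast. We answer both questions in the symmetry class of \cite{DKSW}.

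\begin{hypothesis}\label{hyp:A}\hfill
\begin{itemize}
\item $M$ is given by a smooth proper immersion of $[T_0,T)\times\R\times S^1$ into $[T_0,T)\times\R^3$, with $T<\infty$, of the form
\[ (t,y,\vartheta)\mapsto\big(t,r(t,y)\cos\vartheta,r(t,y)\sin\vartheta,z(t,y)\big). \]
\item $M$ is timelike and has vanishing mean curvature.
\item The function $r$ is positive and even in $y$, and $z$ is odd in $y$.
\end{itemize}
\end{hypothesis}

We call the circle $y=0$ the \emph{neck} and denote its radius by $\lambda(t):=r(t,0)$. A neck can close at the speed of light, as the cylinder $r=\cos t$ shows. We are concerned with the opposite regime, in which it closes slowly.

\subsection{Main results}

The first result identifies the profile. No closeness of the data to a catenoid is assumed.

\begin{theorem}[Slow pinches are catenoidal]\label{thm:gap}
There exists an absolute constant $c_0>0$ with the following property. Assume Hypothesis \ref{hyp:A}, and suppose that $\lambda(t)\to0$ as $t\to T$ and $|\lambda'(t)|\leq c_0$ for $t$ close to $T$. Then $\lambda'(t)\to0$, and the time slices of $M$, dilated by $\lambda(t)^{-1}$, converge to the catenoid in $C^1$ on bounded intrinsic neighborhoods of the neck.
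\end{theorem}

\begin{theorem}[Classification of the rates]\label{thm:class}
Under the assumptions of Theorem \ref{thm:gap}, exactly one of the following holds as $\tau=T-t\to0$.
\begin{itemize}
\item[$(R_1)$] $\lambda(t)\sim 4e^{-2}\,\tau\, e^{-\sqrt{2|\log\tau|}}$.
\item[$(R_k)$] $\lambda(t)\sim c\,\tau^k|\log\tau|^{-\frac{k}{k-1}}$ for an integer $k\geq2$ and a constant $c>0$.
\item[$(R_\infty)$] $\lambda(t)=O(\tau^N)$ for every $N$.
\end{itemize}
\end{theorem}

No entry can be removed from this list.

\begin{theorem}[Existence]\label{thm:ex}
Let $\epsilon>0$. For every integer $k\geq1$ there exists a hypersurface $M$ satisfying Hypothesis \ref{hyp:A} and $(R_k)$. For every $\gamma>0$ there exists one with $\lambda(t)=\exp(-\tau^{-\gamma})$. In all cases the normal velocity is at most $\epsilon$ everywhere on $M$, and the initial data agree with those of a catenoid at rest outside a compact set.
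\end{theorem}

Thus these solutions stay uniformly timelike while their curvature blows up.

\begin{remark}
The rate $(R_1)$ has no free constant, and it is stable up to one parameter: for an open set of incoming waves it is reached by adjusting one real number, see Proposition \ref{prop:stab}.
\end{remark}

\begin{remark}
The quantization comes from the smoothness of $M$ across the backward light cone of the singular point. If smoothness is required only inside this cone, then \emph{every} smooth positive function with $|\lambda'|\leq c_0$ is the neck radius of a solution, see Proposition \ref{prop:side}.
\end{remark}

\subsection{Related work}

The stability of planes is due to Brendle \cite{Bre} and Lindblad \cite{Lin}. For the catenoid in $\R^3$ we refer to \cite{KL,DKSW}, and for higher-dimensional catenoids without symmetry to \cite{LOS,OS,Tan}. Singularities of strings and membranes are studied in \cite{EH,NT,Won,CL}, where the typical mechanism is that the surface reaches the speed of light. The work closest to Theorem \ref{thm:ex} is by Bahouri, Marachli, and Perelman \cite{BMP}. They constructed solutions that concentrate a minimal hypersurface asymptotic to the Simons cone, at the rates $\tau^{1+\nu}$ with $\nu$ large and irrational, using the method of Krieger, Schlag, and Tataru \cite{KST}. We are not aware of an earlier construction of a concentrating catenoid, or of a classification of rates, for this equation.

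Rates of the form $(R_1)$ were found for corotational wave maps by Rapha\"el and Rodnianski \cite{RR}, with the sharp constant due to Kim \cite{Kim1}, and for the four-dimensional critical wave equation by Hillairet and Rapha\"el \cite{HR}. Quantized rates were constructed by Rapha\"el and Schweyer \cite{RS} for the harmonic map heat flow and by Jeong \cite{Jeo} for wave maps. The expectation that smoothness reduces a continuum of rates to a discrete set is formulated in \cite{KN}. Classification results of this kind for parabolic and Schr\"odinger equations can be found in \cite{Miz,Kim2,JKKK}.

\subsection{Method of proof}

In null coordinates the equation is a semilinear system in $1+1$ dimensions, so the roles of space and time can be exchanged. We treat $\lambda$ as a Cauchy datum and solve away from the neck. This controls the whole backward cone in terms of $\lambda$, and no approximate solution is needed. The estimates rest on a maximum principle and on a mean value formula in the spirit of Weinberger \cite{Wei}.

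In the time direction, the normal velocity and one derivative of the null direction satisfy an exact linear system that preserves positivity. It holds in every Lorentz frame moving along the axis, and comparing frames yields a second maximum principle. We combine this with a Liouville theorem for Eq.~\eqref{eq:lin}, following the compactness and rigidity scheme of Martel and Merle \cite{MM}, to prove Theorem \ref{thm:gap}. The Liouville theorem is deduced from the dispersive estimate of \cite{DK} and the fact that $V$ is nonresonant.

Far from the neck the height $z$ is approximately a two-dimensional wave with a point source of strength $\lambda(t)$. Matching it with the catenoid suggests that
\[ \int_{\lambda(t)/4}^1\frac{\lambda(t-x)}{x}\,dx\approx\mbox{a smooth function of }t. \]
A similar nonlocal equation appears in the work of D\'avila, del Pino, and Wei \cite{DPW} on the harmonic map flow. We derive a precise version by Green's identity on the membrane, using a null vector field of length $r$ as a substitute for the scaling vector field. Its analysis gives Theorem \ref{thm:class}. For finite $k$, Theorem \ref{thm:ex} then follows by a topological shooting argument, as for instance in \cite{CMM,RS}. In the flat case we simply prescribe $\lambda$.

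\subsection{Further discussion}

Both symmetries in Hypothesis \ref{hyp:A} are used throughout. We make no statement about necks that close with speed larger than $c_0$, or about a continuation beyond time $T$. The construction for $(R_k)$ adjusts $k+1$ parameters, one of which fixes $T$. This suggests that $(R_k)$ has codimension $k$, but we do not prove that the corresponding data form a manifold.

\subsection{Notations and conventions}

From now on $T=0$. We write $f\lesssim g$ for $f\leq Cg$, $f\simeq g$ for $f\lesssim g\lesssim f$, and $f\sim g$ if $f/g\to1$. The symbol $O(\tau^\infty)$ means $O(\tau^N)$ for every $N$. We fix a small absolute constant $\epsilon_0>0$, and $c_0\ll\epsilon_0$ is decreased finitely many times. The implicit constants in Section \ref{sec:null}, Lemma \ref{lem:mp}, and Proposition \ref{prop:gap} are absolute. Elsewhere they may depend on the constants in the hypotheses, on $k$, and on the number of derivatives.

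\section{The equation in null coordinates}\label{sec:null}

\subsection{A first order system}

We parametrize the profile surface $\Phi=(t,r,z)$ in $\R^{1+2}$ by null coordinates $(u,v)$. The mean curvature vanishes if and only if
\begin{equation}\label{eq:main}
(r\Phi_u)_v+(r\Phi_v)_u=\langle\Phi_u,\Phi_v\rangle\,(0,1,0),
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the Minkowski product. This semilinear equation implies that $r\langle\Phi_u,\Phi_u\rangle$ is independent of $v$ and $r\langle\Phi_v,\Phi_v\rangle$ is independent of $u$, so the null conditions propagate. Hence we have local well-posedness for data on a spacelike curve, on a timelike curve, or on two intersecting null curves. We call the curves $u=\mathrm{const}$ \emph{outgoing rays} and the curves $v=\mathrm{const}$ \emph{incoming rays}, and we write
\[ \Phi_u=a(1,-\cos\alpha,-\sin\alpha),\quad \Phi_v=b(1,\cos\beta,\sin\beta),\quad Z=\tfrac rb\partial_v,\quad \Zb=\tfrac ra\partial_u \]
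with $a,b>0$. Then Eq.~\eqref{eq:main} is equivalent to
\begin{equation}\label{eq:sys}
\Zb\beta=-Z\alpha=\tfrac12(\sin\alpha+\sin\beta),\qquad Z\log a=\Zb\log b=\tfrac12(\cos\alpha-\cos\beta).
\end{equation}
If $t$ stays bounded and $r$ stays away from zero, then $a$ and $b$ stay bounded from above and below, and the solution continues smoothly. It is a timelike immersion as long as $|\alpha-\beta|<\pi$. From Eq.~\eqref{eq:sys} we obtain
\begin{equation}\label{eq:comm}
[\Zb,Z]=-\tfrac12(3\cos\alpha-\cos\beta)Z-\tfrac12(3\cos\beta-\cos\alpha)\Zb.
\end{equation}

Next, we set
\[ \theta:=\tfrac12(\alpha+\beta),\qquad \omega:=\tfrac12(\alpha-\beta),\qquad p:=-Z\beta-\sin\beta. \]
Here $\theta$ is the tangent angle of the profile curve and $\sin\omega$ is its normal velocity. Eqs.~\eqref{eq:sys} and \eqref{eq:comm} give
\[ 2\Zb Z\beta=(2\cos\beta-3\cos\alpha)Z\beta-\tfrac32\cos\beta\,(\sin\alpha+\sin\beta), \]
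and therefore
\begin{equation}\label{eq:coop}
\begin{aligned}
2Z\omega&=p-\cos\theta\sin\omega,\\
2\Zb p&=-(3\cos\alpha-2\cos\beta)p+(\cos\omega+5\sin\beta\sin\theta)\sin\omega.
\end{aligned}
\end{equation}
We also note the identity
\begin{equation}\label{eq:flux}
Z(r\sin\beta)=-p\,Zr.
\end{equation}

We normalize the coordinates by $u=v=t$ on the neck. By the reflection symmetry it suffices to consider $u\leq v$, and on the neck we have
\begin{equation}\label{eq:neck}
\Phi=(t,\lambda,0),\qquad a=b=\tfrac12,\qquad\theta=\tfrac\pi2,\qquad\sin\omega=\lambda'.
\end{equation}
Since $Z+\Zb=2\lambda\frac{d}{dt}$ there, it follows that
\begin{equation}\label{eq:bc}
2\lambda\tfrac{d}{dt}\omega=p\qquad\mbox{on the neck}.
\end{equation}
For the catenoid, $t=\frac12(u+v)$, $y=\frac12(v-u)$, $\alpha=\beta=\arccot y$, and $\omega=p=0$.

\subsection{Evolution in the spatial direction}

Let $\lambda$ be a smooth positive function on an interval $I$. We solve Eq.~\eqref{eq:main} with the Cauchy data \eqref{eq:neck} on the triangle $\mc D_I:=\{(u,v)\in I^2:u\leq v\}$.

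\begin{lemma}\label{lem:near}
For every $R\geq1$ there exist $\nu_R,C_R>0$ such that the following holds. Suppose that $t_1\in I$, $|I|\leq R\lambda(t_1)$, and $|\lambda'|\leq\nu\leq\nu_R$. Then the solution exists on $\mc D_I$. After translating and scaling to $t_1=0$ and $\lambda(t_1)=1$, the functions $\Phi,a,b,\alpha,\beta$ differ from those of the catenoid by at most $C_R\nu$.
\end{lemma}

\begin{proof}
The data differ by $O(R\nu)$. We integrate Eq.~\eqref{eq:sys} and the formula for $\Phi_v$ along the rays and apply Gronwall's inequality in the variable $v-u$.
\end{proof}

We set $R_0:=4/\epsilon_0$ and denote by $\Gamma$ the curve $v=u+R_0\lambda(u)$. If $|\lambda'|\leq c_0$, every ray meets $\Gamma$ at most once. The region between the neck and $\Gamma$ is the \emph{inner zone}, and the region beyond $\Gamma$ is the \emph{outer zone}.

\begin{proposition}\label{prop:side}
If $|\lambda'|\leq c_0$ on $I$, then the solution exists on $\mc D_I$, and $|\alpha|,|\beta|\leq\epsilon_0$ in the outer zone. At the point $(u,v)$ we have
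\begin{equation}\label{eq:geom}
r\simeq\lambda(u)+t-u\simeq\lambda(v)+v-t
\end{equation}
and, for every $\Lambda\geq\max_{[u,v]}\lambda$,
\begin{equation}\label{eq:side}
|z|\lesssim\Lambda\log(2+r/\Lambda),\qquad|\alpha|+|\beta|\lesssim(\Lambda/r)^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:near} the solution exists in the inner zone, and $|\alpha|,|\beta|<\epsilon_0$ on $\Gamma$. Beyond $\Gamma$ we use $r$ as the parameter on the rays. Then
\begin{equation}\label{eq:dr}
\frac{d\alpha}{dr}\Big|_{u}=-\frac{\sin\alpha+\sin\beta}{2r\cos\beta},\qquad\frac{d\beta}{dr}\Big|_{v}=-\frac{\sin\alpha+\sin\beta}{2r\cos\alpha}.
\end{equation}
The larger of $|\alpha|$ and $|\beta|$ cannot increase along its ray, so the bound $\epsilon_0$ persists. Consequently, $r$ increases away from the neck on both families of rays, with $|dr/dt|\simeq1$. This gives global existence and Eq.~\eqref{eq:geom}.

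By Eq.~\eqref{eq:main} the form $r(z_v\,dv-z_u\,du)$ is closed. Integrating it around $\mc D_{[u,v]}$ we obtain
\[ 2rz(u,v)=\int_{\gamma_1}z\,dr+\int_{\gamma_2}z\,dr+\int_u^v\lambda\sqrt{1-\lambda'^2}\,dt, \]
where $\gamma_1,\gamma_2$ are the two rays from the neck to $(u,v)$. Let $H(\rho)$ be the supremum of $|z|$ over the part of $\mc D_{[u,v]}$ where $r\leq\rho$, and let $\bar H(\rho):=\rho^{-1}\int_0^\rho H$. Eq.~\eqref{eq:geom} gives $H(\rho)\lesssim\rho$ and $v-u\lesssim r$. The inner zone contributes $O(\Lambda^2)$ to the first two integrals. Hence $H\leq\bar H+C\Lambda$, that is, $\rho\bar H'\leq C\Lambda$. This proves the bound for $z$.

On an outgoing ray $dz/dr=\tan\beta$. Thus $\tilde\alpha:=\alpha+\frac{z}{2r}$ satisfies
\[ \frac{d\tilde\alpha}{dr}=-\frac{q}{r}\tilde\alpha+O\Big(\frac{|z|}{r^2}\Big),\qquad q=\frac{\sin\alpha}{2\alpha\cos\beta}\geq\frac12-\alpha^2. \]
Since $q\geq\frac25$, we first get $|\alpha|\lesssim(\Lambda/r)^{2/5}$. Then $\int_\Lambda^r\alpha^2\frac{dr}{r}\lesssim1$, and the same equation gives the exponent $\frac12$. The bound for $\beta$ follows in the same way along the incoming ray.
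\end{proof}

The map $(u,v)\mapsto(t,r)$ is injective on the outer zone. Indeed, two points with the same value of $t$ are joined by a segment of an outgoing ray and a segment of an incoming ray, and $r$ increases along both.

\begin{definition}
A \emph{slow pinch} is a solution from Proposition \ref{prop:side} with $I=[t_0,0)$ and $\lambda(t)\to0$ as $t\to0$. It is \emph{regular} if the ray $u=t_0$, parametrized by $t$, extends smoothly to its endpoint $v=0$.
\end{definition}

A regular slow pinch is smooth up to $v=0$ on $u<0$, in the coordinates $u$ and $t(t_0,v)$, because $r$ is locally bounded from below. We may therefore increase $t_0$ freely. By uniqueness, a hypersurface as in Theorem \ref{thm:gap} contains a slow pinch. This pinch is regular, since by Eq.~\eqref{eq:geom} the ray $u=t_0$ ends at a negative time.

\section{Maximum principle and vector field bounds}

\subsection{Moving frames}

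Let $\omega^\zeta$ and $p^\zeta$ be the quantities $\omega$ and $p$ computed in the Lorentz frame that moves along the $z$-axis with velocity $\zeta$. The boost preserves $u$, $v$, $r$, and Eq.~\eqref{eq:main}. It replaces $\sin\alpha$ by $\frac{\sin\alpha+\zeta}{1+\zeta\sin\alpha}$ and $\sin\beta$ by $\frac{\sin\beta-\zeta}{1-\zeta\sin\beta}$, and one finds
\[ p^\zeta=\frac{(1-\zeta^2)p+\zeta(1-2\zeta\sin\beta+\sin^2\beta)}{(1-\zeta\sin\beta)^2}. \]
Suppose that $|\alpha|,|\beta|,|\zeta|\leq3\epsilon_0$. With coefficients $k_i=1+O(\epsilon_0)$ we then have
\begin{equation}\label{eq:boost}
\omega^\zeta=\omega+k_1\zeta,\qquad p^\zeta=k_2p+k_3\zeta,
\end{equation}
and Eq.~\eqref{eq:coop} in the moving frame reads
\begin{equation}\label{eq:coop2}
2r\frac{d\omega^\zeta}{dr}\Big|_u=k_4p^\zeta-k_5\omega^\zeta,\qquad-2r\frac{dp^\zeta}{dr}\Big|_v=k_6\omega^\zeta-k_7p^\zeta.
\end{equation}
Both left-hand sides are derivatives toward the future. Hence the joint positivity of $\omega^\zeta$ and $p^\zeta$ propagates forward in time, and so does their joint negativity.

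\begin{lemma}\label{lem:mp}
Let $|\lambda'|\leq\nu\leq c_0$ on $I=[t_0,t_1]$. Suppose that the ray $u=t_0$ is prolonged to a smooth null curve on which $|p|\leq\nu$. Then the solution extends along all outgoing rays that meet the outer zone of $\mc D_I$, for all values of $v$ covered by the prolongation. In the extension $|\alpha|,|\beta|\leq2\epsilon_0$, and everywhere
\[ |\omega|+|p|\leq C_1\nu \]
with an absolute constant $C_1$.
\end{lemma}

\begin{proof}
From now on we count the extension as part of the outer zone. By Lemma \ref{lem:near}, $|\omega|\leq C\nu$ in the inner zone. Let $\zeta=2(C+1)\nu$. Outgoing rays enter the outer zone through $\Gamma$, where $\omega^{-\zeta}<0<\omega^\zeta$. Incoming rays enter it through $u=t_0$, where $p^{-\zeta}<0<p^\zeta$. These signs persist as long as $|\alpha|,|\beta|\leq3\epsilon_0$, and Eq.~\eqref{eq:boost} gives $|\omega|+|p|\lesssim\nu$. In the extension, Eq.~\eqref{eq:flux} now yields $|\beta|\leq\epsilon_0$, and so $|\alpha|\leq|\beta|+2|\omega|\leq2\epsilon_0$. This closes the continuity argument. The solution continues because $r$ increases along outgoing rays and $|dr/dt|\simeq1$ along incoming ones. Finally, the bound for $p$ in the inner zone follows from Eq.~\eqref{eq:coop} and Gronwall's inequality.
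\end{proof}

\subsection{Bounds involving the vector field $Z$}

\begin{lemma}\label{lem:vf}
In the situation of Lemma \ref{lem:mp}, suppose that $|Z^j\beta|\leq K_j$ on $u=t_0$ for all $j\geq1$. Then $|Z^j\alpha|+|Z^j\beta|$ is bounded everywhere by a constant that depends only on $j$ and $K_1,\dots,K_j$.
\end{lemma}

\begin{proof}
Eqs.~\eqref{eq:sys} and \eqref{eq:comm} give, by induction,
\[ \Zb Z^j\beta=\tfrac12\big[(j+1)\cos\beta-3j\cos\alpha\big]Z^j\beta+F_j(\alpha,\beta,Z\beta,\dots,Z^{j-1}\beta) \]
with smooth functions $F_j$. In the outer zone the coefficient of $Z^j\beta$ is at most $-\frac14$. Thus $Z^j\beta$ stays bounded along incoming rays once the lower derivatives are bounded. Crossing the inner zone costs only a constant, since $\int dt/r\lesssim1$ there. The bounds for $\alpha$ follow from Eq.~\eqref{eq:sys}.
\end{proof}

We need decay in the backward cones of Minkowski space, which are slightly larger than those of the membrane. Let $R_1\gg R_0$ be a large absolute constant.

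\begin{lemma}\label{lem:cone}
In the situation of Lemma \ref{lem:vf}, let $\lambda\leq\Lambda$ on $[u_1,t_1]\subset I$. On the set where $u_1\leq u\leq t_1-R_1\Lambda$ and $t+r\leq t_1$ we have, for all $j\geq0$,
\[ |Z^j\alpha|+|Z^j\beta|\lesssim\min\{1,(\Lambda/r)^{\frac12}\}. \]
\end{lemma}

\begin{proof}
On the incoming ray $v=t_1$ we have $\frac{d}{dt}(t+r)=1-\cos\alpha\lesssim\min\{1,\Lambda/r\}$. Hence $t+r\geq t_1-C\Lambda\log(2+r/\Lambda)$ on this ray. An outgoing ray therefore stays in our set for a time at most $C\Lambda\log(2+r/\Lambda)$ after crossing $v=t_1$. Since $|dz/dt|\leq1$ and $|d\alpha/dt|\leq1/r$, the bounds \eqref{eq:side} for $z$ and $\alpha$ hold on the whole set.

Now let $r\gg\Lambda$ and consider the segment of the outgoing ray between the radii $r/2$ and $r$. There $|z|\lesssim r(\Lambda/r)^{3/4}$, and $|d^jz/dt^j|\lesssim r^{1-j}$ for $j\geq1$ by Lemma \ref{lem:vf}. Interpolation gives $|d^jz/dt^j|\lesssim r^{1-j}(\Lambda/r)^{1/2}$. This is the claim for $\beta$, because $dz/dt=\sin\beta$. The claim for $\alpha$ follows from Eq.~\eqref{eq:sys}.
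\end{proof}

\section{Convergence to the catenoid}

\subsection{A Liouville theorem}

Let $A=-\partial_y^2+V$ on the half-line, with $V$ from Eq.~\eqref{eq:lin} and a Neumann condition at $y=0$. This operator has exactly one eigenvalue, $-\kappa^2<0$, with a positive and exponentially decaying eigenfunction $Y$, see \cite[Section 2.2]{DKSW}. Let $P_c$ be the orthogonal projection onto $Y^\perp$. By \cite[Theorem 1.1]{DK} for the projected evolution, see also \cite[Section 2.3]{DKSW}, we have
\begin{equation}\label{eq:DK}
\Big\|\langle y\rangle^{-\frac12}\frac{\sin(t\sqrt A)}{\sqrt A}P_cg\Big\|_{L^\infty}\lesssim\langle t\rangle^{-\frac12}\big\|\langle y\rangle^{\frac12}g\big\|_{L^1}.
\end{equation}
In the variables $\psi=r^{1/2}\omega$ and $\Pi=\frac12r^{-1/2}p$, the linearization of Eqs.~\eqref{eq:coop} and \eqref{eq:bc} at the catenoid is
\begin{equation}\label{eq:linsys}
(\partial_t+\partial_y)\psi=\Pi,\qquad(\partial_t-\partial_y)\Pi=-V\psi,\qquad\partial_t\psi(t,0)=\Pi(t,0).
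\end{equation}
This is Eq.~\eqref{eq:lin} with the Neumann condition.

\begin{lemma}\label{lem:liouville}
Let $(\psi,\Pi)$ be a continuous solution of Eq.~\eqref{eq:linsys} on $\{0\leq y\leq-t\}$ with $|\psi|\lesssim\langle y\rangle^{1/2}$ and $|\Pi|\lesssim\langle y\rangle^{-1/2}$. Then $\psi=ce^{\kappa t}Y$ for some $c\in\R$.
\end{lemma}

\begin{proof}
After a one-sided mollification in $t$ we may assume that the solution is smooth and that its time derivatives obey the same bounds. We have $\Pi(t,y)=-\int_y^\infty V\psi\,dy'$, where the integral is taken along the incoming ray. On this ray $2\psi_t=\Pi-\frac{d}{dy'}\psi$, and an integration by parts gives $|\Pi_t|\lesssim\langle y\rangle^{-3/2}$.

Let $\eta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and evaluate it at $t-\langle y\rangle+n$. Then $F_n:=(\partial_t^2+A)(\eta\psi_t)$ is given by
\[ F_n=2\eta'\Big[\tfrac{y}{\langle y\rangle}\Pi_t+\big(1-\tfrac{y}{\langle y\rangle}\big)\psi_{tt}\Big]+\big(\eta''\langle y\rangle^{-2}+\eta'\langle y\rangle^{-3}\big)\psi_t=O(\langle y\rangle^{-\frac32}). \]
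We extend $F_n$ by zero to $y>-t$ and obtain $\|\langle y\rangle^{1/2}F_n(s)\|_{L^1}\lesssim\langle s+n\rangle^{-1}$. The function $\eta\psi_t$ satisfies the Neumann condition and vanishes for $t\leq-n$. Duhamel's formula, finite speed of propagation, and Eq.~\eqref{eq:DK} yield
\[ \eta\psi_t=a_n(t)Y(y)+O\Big(\langle y\rangle^{\frac12}\int_{-n}^t\langle t-s\rangle^{-\frac12}\langle s+n\rangle^{-1}ds\Big). \]
Letting $n\to\infty$ we find $\psi_t=a(t)Y$. Then $a''=\kappa^2a$, and $a$ is bounded as $t\to-\infty$. Hence $\psi=ce^{\kappa t}Y+\psi_0(y)$, where $\psi_0$ is a static Neumann solution with $|\psi_0|\lesssim\langle y\rangle^{1/2}$. The static Neumann solutions are the multiples of $\langle y\rangle^{1/2}(1-\frac{y}{\langle y\rangle}\arsinh y)$, and so $\psi_0=0$.
\end{proof}

\begin{lemma}\label{lem:eject}
For every $C_2>0$ there exist $T_2,\nu_2>0$ with the following property. Suppose that $\nu:=|\lambda'(t_1)|\in(0,\nu_2]$ and $|\omega|+|p|\leq C_2\nu$ on $\mc D_{[t_1-T_2\lambda(t_1),t_1]}$. Then $\lambda\lambda''/\lambda'\geq\kappa/2$ at $t_1$.
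\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $T_2\to\infty$ and $\nu\to0$, normalized by $t_1=0$ and $\lambda(0)=1$. By Lemma \ref{lem:near} they converge to the catenoid locally uniformly on $\{u\leq v\leq0\}$. The functions $\psi=r^{1/2}\omega/\nu$ and $\Pi=r^{-1/2}p/(2\nu)$ are $O(r^{1/2})$ and $O(r^{-1/2})$, and they solve Eq.~\eqref{eq:linsys} up to errors that tend to zero locally uniformly.

On compact sets, $\psi$ is thus uniformly Lipschitz in $v$ and along the neck, and $\Pi$ is uniformly Lipschitz in $u$. Integrating the first equation from the neck shows that $\psi$ is within $o(1)$ of a uniformly Lipschitz function, so a subsequence converges locally uniformly. Integrating the second equation over long incoming segments, with $|\Pi|\lesssim r^{-1/2}$ at the far end, shows that $\Pi$ converges as well. By Lemma \ref{lem:liouville} the limit is $ce^{\kappa t}Y$, and $c\neq0$ since $|\psi(0,0)|\to1$. Now Eq.~\eqref{eq:bc} gives $\lambda\lambda''/\lambda'\to\kappa$ at $t=0$, a contradiction.
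\end{proof}

\subsection{Decay of the velocity}

Theorem \ref{thm:gap} follows from Lemma \ref{lem:near} and the next result.

\begin{proposition}\label{prop:gap}
For a regular slow pinch, $\omega$ and $p$ tend to zero as $u\to0$, uniformly in $v\in[u,0)$.
\end{proposition}

\begin{proof}
Let $\mu:=\limsup_{t\to0}|\lambda'|$. All limits below are taken in the outer zone as $u\to0$, so that $r\to0$. The incoming rays in question start on $u=t_0$, where $p$ is bounded and $r\gtrsim|t_0|$. Since $|\omega|\leq\epsilon_0$, the second equation in \eqref{eq:coop2} gives $\limsup|p|\leq2\epsilon_0$. Hence there is a least $\zeta\in[0,3\epsilon_0]$ such that
\begin{equation}\label{eq:liminf}
\liminf\omega^\zeta\geq0,\qquad\liminf p^\zeta\geq0.
\end{equation}
We claim that $\zeta\leq C\mu$. If not, then $\zeta>0$, and by Lemma \ref{lem:near} we have $\omega^\zeta\geq\zeta/2$ on $\Gamma$ for $u$ close to $0$. We show that both inequalities in \eqref{eq:liminf} are then strict, which contradicts the choice of $\zeta$. In this argument $c>0$ may depend on $\zeta$.

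Consider a point $(u,v)$ with radius $\rho$. Let $u_1<u_2<u$ be the values at which its incoming ray has radius $2K\rho$ and $K\rho$. By Eq.~\eqref{eq:geom} we can fix the absolute constant $K$ so large that $\rho\leq u-u_i\lesssim\rho$. Let $\delta>0$ be small depending on $\zeta$. We distinguish two cases.
\begin{itemize}
\item Suppose that $\lambda\leq\delta\rho$ on $[u_1,u]$, and set $J:=[u_1,u_2]$. For $u'\in J$ the point $(u',u)$ lies in the outer zone and has radius $\simeq\rho$. There $|\omega|\lesssim\delta^{1/2}$ by Eq.~\eqref{eq:side}, so $\omega^\zeta\geq\zeta/2$.
\item Otherwise $\lambda\geq\delta\rho/2$ on an interval $J\subset[u_1,u]$ of length $\delta\rho$. The rays $u'\in J$ cross $\Gamma$ at a radius $\gtrsim\delta\rho$, with $\omega^\zeta\geq\zeta/2$. Moreover, $a(u',v)\geq c$ by Eq.~\eqref{eq:sys}.
\end{itemize}
In both cases $r$ varies by at least $c\rho$ on the segment $J\times\{v\}$. The first equation in \eqref{eq:coop2}, together with $p^\zeta\geq-o(1)$, gives $\omega^\zeta\geq c-o(1)$ on this segment. Integrating the second equation from $u_1$ to $u$ and using \eqref{eq:liminf}, we obtain $p^\zeta(u,v)\geq c-o(1)$. Thus $\liminf p^\zeta>0$. Integrating the first equation from $\Gamma$ then gives $\liminf\omega^\zeta>0$, and the claim follows.

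The same argument applies with all signs reversed, and the inner zone is treated as in Lemma \ref{lem:mp}. Hence $\limsup(|\omega|+|p|)\leq C\mu$ on the whole triangle, with an absolute constant $C$. Suppose that $\mu>0$. If $c_0$ is small, Lemma \ref{lem:eject} with $C_2=4C$ applies at every late time where $|\lambda'|\geq\mu/2$. From such a time on we have $(\log|\lambda'|)'\geq\kappa/(2\lambda)$. This is impossible because $\int^0dt/\lambda=\infty$.
\end{proof}

\section{The equation for the neck radius}

In this section we assume that $|\lambda'|\leq c_0$ on an interval of negative times that starts at $t_0$. We also assume that the ray $u=t_0$ is prolonged beyond $t+r=0$, with $|p|\leq c_0$ and $|Z^j\beta|\leq K_j$ on it. We set
\[ m:=\lambda\sqrt{1-\lambda'^2}. \]

\subsection{Green's identity}

Let $\chi:=((t_1-t)^2-r^2)^{-1/2}$ for $t+r<t_1$, and $\chi:=0$ otherwise. We define
\begin{equation}\label{eq:w}
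w(u,t_1):=\int\Big[2r\sin\beta+z\cos\beta+\frac{rz(1-\cos\beta)}{t_1-t+r}\Big]\chi\,dt,
\end{equation}
where the integral is taken along the outgoing ray $u$. For a free wave $z$ on a plane, this is the formula for $z(t_1,0)$ in terms of characteristic data. By Lemma \ref{lem:mp}, $w(u,t_1)$ is defined and smooth in $t_1$ if $t_1-u\geq R_1\max_{[u,t_1]}\lambda$.

\begin{lemma}\label{lem:green}
Let $t_0\leq u_1<u_2<t_1$ and $\lambda\leq\Lambda$ on $[u_1,t_1]$. Suppose that $\rho:=t_1-u_2\geq R_1\Lambda$ and $t_1-u_1\leq8\rho$. Then, for all $j\geq0$,
\[ \Big|\partial_{t_1}^j\Big[w(u_2,t_1)-w(u_1,t_1)+\int_{u_1}^{u_2}\frac{m(s)}{t_1-s}\,ds\Big]\Big|\lesssim\Lambda^{\frac32}\rho^{-\frac12-j}. \]
\end{lemma}

\begin{proof}
Consider the form
\[ \Omega:=\chi\,r(z_v\,dv-z_u\,du)-z\,r(\chi_t\,dr+\chi_r\,dt). \]
The computations that follow are justified by mollifying $\chi$ in $t_1$. Both $r(z_v\,dv-z_u\,du)$ and $r(\chi_t\,dr+\chi_r\,dt)$ are closed, the latter because $\chi$ solves the radial wave equation in two dimensions. With $\partial_\pm=\partial_t\pm\partial_r$ we find
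\[ d\Omega=r\,(N_+\partial_+\chi-N_-\partial_-\chi)\,ab\,du\wedge dv, \]
where $N_+=\sin\beta\,(1-\cos\alpha)$ and $N_-=\sin\alpha\,(1-\cos\beta)$. On the neck $\Omega=m\chi\,dt$. On an outgoing ray we have $\chi_t\cos\beta+\chi_r=\frac{d\chi}{dt}-(1-\cos\beta)\partial_-\chi$ and $\partial_-\chi=\chi/(t_1-t+r)$. An integration by parts shows that the integral of $\Omega$ over the ray is $w$. Stokes' theorem gives
\[ w(u_2,t_1)-w(u_1,t_1)+\int_{u_1}^{u_2}\frac{m(s)\,ds}{\sqrt{(t_1-s)^2-\lambda(s)^2}}=\iint_{u_1\leq u\leq u_2}d\Omega. \]
Dropping $\lambda(s)^2$ changes the $j$-th derivative by $O(\Lambda^3\rho^{-2-j})$, so it remains to estimate the right-hand side.

On the support of $\chi$ we have $r\lesssim\rho$ and $t_1-t+r\simeq\rho$, by Eq.~\eqref{eq:geom}. Lemma \ref{lem:cone} gives $|Z^iN_\pm|\lesssim\min\{1,(\Lambda/r)^{3/2}\}$. The measure $ab\,du\,dv$ is comparable to $dt\,dr$ in the outer zone, and the inner zone has measure $O(\rho\Lambda)$. We split the integral by a smooth cut-off at $r\simeq c\rho$, with $c$ a small absolute constant. For $r\lesssim c\rho$ we have $t_1-t-r\simeq\rho$ and hence $|\partial_{t_1}^j\partial_\pm\chi|\lesssim\rho^{-2-j}$. This part is bounded by
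\[ \rho^{-2-j}\Big(\rho\Lambda^2+\rho\int_0^\rho r(\Lambda/r)^{\frac32}dr\Big)\lesssim\Lambda^{\frac32}\rho^{-\frac12-j}. \]
The other part lies in the outer zone, since $R_1$ is large. There we use $\xi=t+r$ as the parameter on each outgoing ray, so that $b\,dv=d\xi/(1+\cos\beta)$. The distribution $\partial_{t_1}^j\partial_\pm\chi$ is a linear combination of the terms
\[ (t_1-t+r)^{-\frac12-i}\,\partial_\xi^l(t_1-\xi)_+^{-\frac12},\qquad i+l=j+1. \]
We integrate by parts $l$ times along the ray. Each derivative $\partial_\xi=(r+r\cos\beta)^{-1}Z$ costs a factor $\rho^{-1}$, also when it falls on $a$, by Eq.~\eqref{eq:sys}. The result is bounded by
\[ \rho\,(\Lambda/\rho)^{\frac32}\rho^{-\frac32-j}\iint(t_1-t-r)_+^{-\frac12}dt\,dr\lesssim\Lambda^{\frac32}\rho^{-\frac12-j}.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:neck}
Let $\lambda\leq\Lambda$ on $[u,t]$ and $R_1\Lambda\leq\rho\leq t-u$. Then
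\begin{align}
w(u,t)&=w(t-\rho,t)+\int_\rho^{t-u}\frac{m(t-x)}{x}dx+O(\Lambda^{\frac32}\rho^{-\frac12})\label{eq:fine}\\
&=\int_\Lambda^{t-u}\frac{m(t-x)}{x}dx+O(\Lambda).\label{eq:rough}
\end{align}
For the catenoid, $w(0,\rho)=\log(4\rho)+o(1)$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
Eq.~\eqref{eq:fine} follows by summing Lemma \ref{lem:green} over dyadic scales. For $w(t-\rho,t)$ the bracket in Eq.~\eqref{eq:w} is $O(\rho)$ and $\int\chi\,dt\lesssim1$. So the choice $\rho=R_1\Lambda$ gives Eq.~\eqref{eq:rough}. On the ray $u=0$ of the catenoid, $\chi=(\rho^2-1-2\rho y)^{-1/2}$ and the bracket is $2+\log(2y)+o(1)$ as $y\to\infty$. Thus
\[ w(0,\rho)=\frac12\int_0^1\frac{2+\log(\rho x)}{\sqrt{1-x}}dx+o(1)=\log(4\rho)+o(1).\qedhere \]
\end{proof}

\subsection{Inversion of the logarithmic operator}

The next lemma holds for any function $m$. We write $m_\ell(t):=\ell^{-1}\int_0^\ell m(t-x)dx$.

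\begin{lemma}\label{lem:inv}
Let $X:=\log(\tau/\Lambda)\geq2$ and $|m|\lesssim\Lambda$ on $[-4\tau,-\tau]$. Suppose that
\begin{equation}\label{eq:poly}
\int_\Lambda^\tau\frac{m(t-x)}{x}dx=Q(t)+O(\Lambda),\qquad t\in[-3\tau,-\tau],
\end{equation}
for a polynomial $Q$ of degree at most $k$. Then, for $t\in[-2\tau,-\tau]$ and $1\leq\xi\leq X/2$,
\[ m_{\Lambda e^\xi}(t)=Q(t)/X+O(\Lambda/\xi). \]
\end{lemma}

\begin{proof}
Eq.~\eqref{eq:poly} implies $|Q|+\tau|Q'|\lesssim\Lambda X$ on $[-3\tau,-\tau]$. Fix $t$, let $\ell=\Lambda e^\xi$ with $1\leq\xi\leq X$, and set $g(\xi):=m_\ell(t)$. We average Eq.~\eqref{eq:poly} over $[t-\ell,t]$. For $x\leq\ell$ we have $m_\ell(t-x)=g(\xi)+O(\Lambda x/\ell)$. Furthermore,
\[ \int_\ell^\tau m_\ell(t-x)\frac{dx}{x}=\int_\ell^\tau m(t-x)\frac{dx}{x}+O(\Lambda)=\int_\ell^\tau m_x(t)\frac{dx}{x}+O(\Lambda), \]
where the last step uses $m(t-x)=\partial_x(xm_x(t))$. Hence
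\[ \xi g(\xi)+\int_\xi^Xg=Q(t)+E(\xi),\qquad|E(\xi)|\lesssim\Lambda(1+Xe^{\xi-X}). \]
The function $G(\xi):=Q(t)-\int_\xi^Xg$ therefore satisfies $(G/\xi)'=E/\xi^2$ and $G(X)=Q(t)$. It follows that $G/\xi=Q(t)/X+O(\Lambda/\xi)$. Since $g=(G+E)/\xi$, this proves the claim.
\end{proof}

\section{Classification of the rates}\label{sec:class}

We prove the conclusion of Theorem \ref{thm:class} for every regular slow pinch. By Proposition \ref{prop:gap} we may assume that $|p|\leq c_0/2$ on $u=t_0$. We prolong this ray by extending $p$ and solving $Z\beta=-p-\sin\beta$, so that the previous section applies.

Let $k\geq1$ and assume that $\lambda=O(\tau^{k-1/2})$, which is true for $k=1$. We show that either $\lambda=O(\tau^{k+1/2})$ or $(R_k)$ holds. The theorem then follows by induction.

\subsection{Reduction to a scalar equation}

Since $\lambda$ is not yet known to vary regularly, we work with an envelope. We write $\tau=e^{-s}$ and set
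\[ f(s):=\tau^{-k}m(-\tau),\quad F(s):=\sup_{s'}e^{-\frac12|s-s'|}f(s'),\quad\Lambda:=2\tau^kF,\quad X:=\log\frac\tau\Lambda. \]
Then $e^{-s/2}\lesssim F\lesssim e^{s/2}$, and $\log F$ is Lipschitz with constant $\frac12$. Consequently,
\begin{equation}\label{eq:env}
(\tau'/\tau)^{k-\frac12}\leq\Lambda(\tau')/\Lambda(\tau)\leq(\tau'/\tau)^{k+\frac12},\qquad\tau\leq\tau',
\end{equation}
and $\lambda\leq\Lambda(\tau)$ on $[-\tau,0)$. The function $X$ is Lipschitz in $s$, with $X\lesssim s$ and $X\to\infty$. For $k=1$ the last assertion uses $\lambda'\to0$. Finally, we define
\[ \mathsf c_j(\tau):=\frac{(-1)^j}{j!}\partial_t^jw(-\tau,0),\qquad c(s):=\mathsf c_k(\tau). \]

\begin{lemma}\label{lem:ode}
As $s\to\infty$, and for $|s-s'|\leq1$, we have
\begin{align}
c(s')-c(s)&=-\int_s^{s'}f+O(Fe^{-X/2}),\label{eq:a}\\
f(s)&=c(s)/X+o(F),\label{eq:b}\\
\int_s^{s+1}f&=c(s)/X+O(F/X).\label{eq:c}
\end{align}
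\end{lemma}

\begin{proof}
Lemma \ref{lem:green} extends to $t_1=0$ by continuity. For $\tau\leq\tau'\leq4\tau$ it gives
\begin{equation}\label{eq:cj}
\mathsf c_j(\tau')-\mathsf c_j(\tau)=\int_\tau^{\tau'}\frac{m(-x)}{x^{j+1}}dx+O(\Lambda\tau^{-j}e^{-X/2}).
\end{equation}
The case $j=k$ is Eq.~\eqref{eq:a}. For $j<k$, Eq.~\eqref{eq:env} shows that $\mathsf c_j(0+)$ exists and $\mathsf c_j(\tau)=\mathsf c_j(0+)+O(\Lambda\tau^{-j})$.

Next, we sum Lemma \ref{lem:green} with $j=k+1$ over the dyadic scales above $4\tau$. By Eq.~\eqref{eq:env} the smallest scale dominates, and so $|\partial_t^{k+1}w(-4\tau,t)|\lesssim\Lambda\tau^{-k-1}$ on $[-3\tau,0]$. Hence
\[ w(-4\tau,t)=\sum_{j\leq k}\mathsf c_j(4\tau)|t|^j+O(\Lambda). \]
By Eq.~\eqref{eq:rough} the left-hand side is $O(\Lambda X)$ on $[-3\tau,-\tau]$. It follows that $|\mathsf c_j(4\tau)|\lesssim\Lambda X\tau^{-j}$. In particular $|c|\lesssim FX$, and $\mathsf c_j(0+)=0$ for $j<k$. Therefore Eq.~\eqref{eq:poly} holds with $Q(t)=c(s)|t|^k$.

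Since $\lambda'\to0$, we have $m_{\Lambda e^\xi}(-\tau)=m(-\tau)+o(\Lambda)$ for each fixed $\xi$. Lemma \ref{lem:inv} with arbitrarily large $\xi$ gives Eq.~\eqref{eq:b}. For Eq.~\eqref{eq:c} we replace $m$ by $m_\ell$ in the integral, where $\ell=\Lambda e^{X/3}$ is evaluated at $s$. This costs $O(F\ell/\tau)$. We then apply Lemma \ref{lem:inv} at each point, noting that $c$ varies by $O(F)$ and $X$ by $O(1)$ on $[s,s+1]$.
\end{proof}

\begin{lemma}\label{lem:dich}
Either $\lambda=O(\tau^{k+1/2})$, or $c>0$ for large $s$, $F\simeq f\sim c/X$, and
\begin{equation}\label{eq:logc}
\log c(s+1)-\log c(s)=-X^{-1}+O(X^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:F}
F(s)\lesssim|c(s)|/X(s)+e^{-s/2}.
\end{equation}
Choose $s'$ with $e^{|s-s'|/2}F(s)\leq2f(s')$. Then $F(s')\leq2f(s')$. If $s'$ lies below a fixed large number, we get $F(s)\lesssim e^{-s/2}$. Otherwise Eq.~\eqref{eq:b} gives $X(s')f(s')\leq2|c(s')|$, and Eq.~\eqref{eq:a} gives $|c(s')|\leq|c(s)|+Cf(s')$. Thus $f(s')\leq4|c(s)|/X(s')$. Since $X$ is Lipschitz, Eq.~\eqref{eq:F} follows.

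If $e^{s/2}|c(s)|$ is bounded, then $F\lesssim e^{-s/2}$, which is the first alternative. Suppose it is unbounded. By Eqs.~\eqref{eq:a} and \eqref{eq:F}, for large $s$ and $|s-s'|\leq1$,
\[ |c(s')-c(s)|\leq\tfrac1{10}|c(s)|+Ce^{-s/2}. \]
Once $e^{s/2}|c(s)|$ is large, it therefore grows at least by the factor $e^{1/4}$ in each unit step. Hence $|c|\gtrsim e^{-s/4}$ and $F\lesssim|c|/X$. Now Eq.~\eqref{eq:b} yields $c>0$ and $F\simeq f\sim c/X$, and Eqs.~\eqref{eq:a}, \eqref{eq:c} yield Eq.~\eqref{eq:logc}.
\end{proof}

From now on we assume the second alternative. We note that $f(s')/f(s)\to1$ uniformly for bounded $|s-s'|$, and that $\lambda\sim m$.

\subsection{The case $k\geq2$}

By definition, $X=(k-1)s-\log c+\log X+O(1)$. Eq.~\eqref{eq:logc} first gives $\log c=o(s)$, and hence $X\sim(k-1)s$. A second application gives $\log c=O(\log s)$, and hence $X=(k-1)s+O(\log s)$. Therefore
\[ \log c(s+1)-\log c(s)=-\frac{1}{(k-1)s}+O\Big(\frac{\log s}{s^2}\Big). \]
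It follows that $s^{1/(k-1)}c(s)$ has a positive limit. Since $f\sim c/X$, this is $(R_k)$.

\subsection{The case $k=1$}

Here we need one more term in the relation between $c$ and $f$. Eq.~\eqref{eq:cj} and dominated convergence give $\mathsf c_0(2\tau)=2f\tau+o(f\tau)$ and $\mathsf c_1(2\tau)=c+f\log2+o(f)$. In the same way Lemma \ref{lem:green} gives the Taylor remainder,
\[ w(-2\tau,-\tau)-\mathsf c_0(2\tau)-\mathsf c_1(2\tau)\tau=-f\int_{2\tau}^\infty\frac{\tau^2\,dx}{x(x-\tau)}+o(f\tau). \]
The integral equals $\tau\log2$, and so
\[ w(-2\tau,-\tau)=(c+2f+o(f))\tau. \]

We compare this with Eq.~\eqref{eq:fine}. Fix $s$ and a large number $R$. For $s'\in[s,s+1]$ let $\tau=e^{-s'}$ and $\rho=Rf(s)\tau$. In the next two formulas, $o(f)$ refers to the limit $s\to\infty$ followed by $R\to\infty$. By Lemma \ref{lem:near} and the last statement of Lemma \ref{lem:neck},
\[ w(-\tau-\rho,-\tau)=f(s')\tau\log\frac{4\rho}{f(s')\tau}+o(f)\tau. \]
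Here we pass to the limit in Eq.~\eqref{eq:w} with $t+r$ as the variable of integration. In the integral in Eq.~\eqref{eq:fine} we substitute $\tau+x=\tau e^\xi$. With $\xi_0=\log(1+Rf(s))$ we obtain
\[ c(s')=f(s')\Big(\log\frac{4}{f(s')}-1\Big)+\int_{\xi_0}^{\log2}\big[f(s'-\xi)-f(s')\big]\frac{e^{2\xi}\,d\xi}{e^\xi-1}+o(f). \]
We average over $s'\in[s,s+1]$. The integral term becomes $o(f)$, because
\[ \int_s^{s+1}\big[f(s'-\xi)-f(s')\big]ds'=\int_{s-\xi}^sf-\int_{s+1-\xi}^{s+1}f=\xi\,o(f). \]
Together with Eq.~\eqref{eq:a}, this shows that $\bar c:=\int_s^{s+1}c$ and $\bar f:=\int_s^{s+1}f$ satisfy
\[ \bar c=\bar f\Big(\log\frac{4}{\bar f}-1+o(1)\Big),\qquad\bar c\,'=-\bar f\big(1+O(\bar f^{\frac12})\big). \]
Define $q(s)\to\infty$ by $\bar c=4(q-1)e^{-q}$. The first relation gives $\bar f=4e^{-q}(1+o(1/q))$, and the second becomes $(q-2)q'=1+o(1/q)$. Hence $(q-2)^2=2s+o(\sqrt s)$, that is, $q=2+\sqrt{2s}+o(1)$. We conclude that $f\sim4e^{-2}e^{-\sqrt{2s}}$. This is $(R_1)$, and Theorem \ref{thm:class} is proved.

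\section{Construction of neck pinches}

We first construct regular slow pinches with the rates in Theorem \ref{thm:ex}. In the last subsection we extend them to complete hypersurfaces.

\subsection{The initial data}

Fix $k\geq1$. We choose small constants in the order $\epsilon\gg\mu\gg\delta$, and the implicit constants do not depend on them. Let $X_0:=\log(1/\delta)$. The data depend on
\[ (d,d_*)\in B:=\{d\in\R^k:|d|\leq\epsilon\}\times[-1,1]. \]
For $t<0$ we set $m_0(t):=\delta(|t|^k+\sum_{j=0}^{k-1}d_j|t|^j)$, and $\lambda_0:=m_0(-1)$. We define the polynomial $q(s)=\sum_{j=1}^kq_js^j$ by
\[ \sum_{j=1}^k\gamma_jq_j(1+t)^j=X_0\big(m_0(t)-\lambda_0\big),\qquad\gamma_j:=\frac{2j+1}{2^{j+1}}\int_0^1\frac{x^j\,dx}{\sqrt{1-x}}. \]
Thus $q_j=O(\delta X_0)$. We prescribe the outgoing ray $u=-1$, parametrized by $s=1+t\in[0,1]$, through
\begin{equation}\label{eq:data}
\beta=\arccot(y_0+s/\lambda_0)+q'(s),\qquad r\sin\beta|_{s=0}=\lambda_0,\qquad z|_{s=0}=0.
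\end{equation}
The number $y_0=O(\mu)$ is determined by $\cos\beta|_{s=0}=2\mu d_*$. This ray and its mirror image are characteristic data for Eq.~\eqref{eq:main}. By uniqueness the solution is symmetric, and its neck satisfies $m(-1)=\lambda_0$ and $\lambda'(-1)=2\mu d_*$.

\begin{lemma}\label{lem:data}
On $u=-1$ we have $|Z^j\beta|\lesssim1$ and $|p|\lesssim\delta X_0$. For $C\delta\leq1+t\leq1$,
\[ w(-1,t)=X_0m_0(t)+\lambda_0\log(1+t)+O(\delta). \]
For $t\geq-\frac34$ the derivatives of the error term are $O(\delta)$ as well.
\end{lemma}

\begin{proof}
Let $\theta_0=\arccot(y_0+s/\lambda_0)$ and $r_0=\lambda_0/\sin\theta_0$. Then $r_0'=\cos\theta_0$, $\theta_0'=-\sin\theta_0/r_0$, and $r=r_0(1+O(\delta X_0))$. This gives the first two bounds. Since $\int_0^1(\theta_0^2+q'^2)ds\lesssim\delta$, we also have
\[ r=s+O(\delta),\quad z=\lambda_0\log(1+s/\lambda_0)+q+O(\delta),\quad r\sin\beta=sq'+O(\delta). \]
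The bracket in Eq.~\eqref{eq:w} is therefore $g+O(\delta)$, where $g=\lambda_0\log(1+s/\lambda_0)+q+2sq'$. Note that $|g'|\lesssim1$ and $|g|(1-\cos\beta)\lesssim\delta$. With $S=1+t$ and the variable $\xi=s+r=2s+O(\delta)$ we find
\[ w(-1,t)=\frac{1}{2\sqrt S}\int_0^S\frac{g(\xi/2)}{\sqrt{S-\xi}}d\xi+O(\delta)=\lambda_0\log\frac{S}{\lambda_0}+\sum_{j=1}^k\gamma_jq_jS^j+O(\delta). \]
This is the stated formula. Let $S\geq\frac14$. On $s\leq\frac1{16}$ the kernel is smooth in $S$, and on $s\geq\frac1{32}$ all discarded terms are $O(\delta)$ together with their derivatives. This gives the last assertion.
\end{proof}

\subsection{The shooting argument}

We extend $m$ to $t<-1$ by $m:=m_0$. Choose $\varphi_0,\dots,\varphi_k\in C_c^\infty(1,2)$ such that $\int\varphi_j(x)x^i\,dx$ is $1$ for $i=j$ and $0$ for all other $i\in\{0,\dots,k\}$. We set
\[ A_j(\tau):=\int\varphi_j(x)m(-\tau x)dx,\qquad P:=(A_0,\dots,A_{k-1})/A_k, \]
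and $\mu(t):=\mu(1+e^{-(1+t)/\delta})$. Then $A_k(1)=\delta$ and $P(1)=d$. Let $t_*\leq0$ be the supremum of the times up to which the neck exists and, with $t=-\tau$,
\begin{gather}
|P(\tau)|\leq\epsilon,\qquad|\lambda'(t)|\leq\mu(t),\label{eq:exit}\\
\sup_{1\leq x\leq2}\Big|m(-\tau x)-\sum_{j=0}^kA_jx^j\Big|\leq\epsilon^2A_k,\qquad A_k\leq2\delta\tau.\label{eq:boot}
\end{gather}
Under these conditions $\tau A_j'=-\int(x\varphi_j)'m(-\tau x)dx=jA_j+O(\epsilon^2A_k)$. Hence
\begin{equation}\label{eq:P}
\tau A_k'=(k+O(\epsilon^2))A_k,\qquad-\tau P_j'=(k-j)P_j+O(\epsilon^2).
\end{equation}
The function $\Lambda:=2A_k$ thus satisfies Eq.~\eqref{eq:env}, and $\frac13\Lambda(\tau)\leq\lambda(-\tau)\leq\Lambda(\tau)$. If $t_*<0$, then $r$ is bounded from below by Eq.~\eqref{eq:geom}, so the solution continues beyond $t_*$.

\begin{lemma}\label{lem:improve}
The inequalities \eqref{eq:boot} are strict at all negative times $t\leq t_*$.
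\end{lemma}

\begin{proof}
We first verify Eq.~\eqref{eq:poly}. For $\tau\geq\frac14$ we take $Q=X_0m_0$. If $1+t\leq C\delta$, Eq.~\eqref{eq:poly} follows from $m(t-x)=m_0(t)+O(\delta x)$ for $x\geq C\delta$. If $1+t\geq C\delta$, it follows from Eq.~\eqref{eq:rough}, Lemma \ref{lem:data}, and
\[ \int_{1+t}^\tau\frac{m(t-x)}{x}dx=-\lambda_0\log(1+t)+O(\delta). \]
For $\tau\leq\frac14$, Lemmas \ref{lem:green} and \ref{lem:data} and Eq.~\eqref{eq:env} give $|\partial_t^{k+1}w(-4\tau,t)|\lesssim\Lambda\tau^{-k-1}$ on $[-3\tau,-\tau]$. By Eq.~\eqref{eq:rough} we may take for $Q$ the Taylor polynomial of $w(-4\tau,\cdot)$ at $-\tau$.

Now we apply Lemma \ref{lem:inv} with $e^\xi=\mu^{-1/2}$. Since $|\lambda'|\leq2\mu$, it yields
\begin{equation}\label{eq:mQ}
m=Q/X+O(\Lambda/|\log\mu|)\qquad\mbox{on }[-2\tau,-\tau].
\end{equation}
For small $\mu$ this makes the first inequality in \eqref{eq:boot} strict.

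If $k\geq2$ or $\tau\geq\frac14$, the second inequality is strict by Eq.~\eqref{eq:P}. Let $k=1$ and $\tau\leq\frac14$. We apply Lemma \ref{lem:green} with $j=1$. Across a dyadic interval $|u|\simeq\sigma$, the integral of $m$ decreases $-\partial_tw(u,-\tau)$ by an amount $\simeq\Lambda(\sigma)/\sigma$. This dominates the error $(\Lambda(\sigma)/\sigma)^{3/2}$. With Lemma \ref{lem:data} we obtain $-Q'\leq\delta X_0+O(\delta)$. If $A_1=2\delta\tau$, then $X=X_0-\log4$, and Eq.~\eqref{eq:mQ} gives $A_1\leq\frac32\delta\tau$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:trans}
Let $t\leq t_*$ be negative. If $|P|=\epsilon$, then $\frac{d}{dt}|P|>0$. If $|\lambda'(t)|=\mu(t)$, then $\frac{d}{dt}\big(|\lambda'(t)|/\mu(t)\big)>0$.
\end{lemma}

\begin{proof}
The first statement follows from Eq.~\eqref{eq:P}. For the second, Lemma \ref{lem:mp} gives $|\omega|+|p|\leq2C_1\mu$. If $1+t\geq T_2\lambda(t)$, then $\lambda''/\lambda'>0$ by Lemma \ref{lem:eject} with $C_2=2C_1$, and we are done.

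Otherwise $1+t\lesssim\delta$, and Lemma \ref{lem:near} applies on $\mc D_{[-1,t]}$. We regard Eqs.~\eqref{eq:coop} and \eqref{eq:bc} as a linear Volterra system for $(\omega,p)$ with given coefficients. Its data are the value of $\omega$ at $(-1,-1)$ and the values of $p$ on $u=-1$. The off-diagonal coefficients are positive, so both components of the solution generated by the first datum have the sign of $d_*$. The solution generated by the second datum is $O(\delta X_0)$. Hence $\lambda\lambda''/\lambda'\geq-C\delta X_0/\mu$. On the other hand $-\lambda\frac{d}{dt}\log\mu(t)\gtrsim1$, and the claim follows for small $\delta$.
\end{proof}

\begin{proposition}\label{prop:finite}
For every $k\geq1$ there is a regular slow pinch with the rate $(R_k)$.
\end{proposition}

\begin{proof}
Suppose that $t_*<0$ for all $(d,d_*)\in B$. By Lemmas \ref{lem:improve} and \ref{lem:trans}, equality holds in one of the conditions \eqref{eq:exit} at $t_*$, the function $t_*$ is continuous on $B$, and $t_*=-1$ on $\partial B$. Then
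\[ (d,d_*)\mapsto\big(P(-t_*),\lambda'(t_*)/\mu(t_*)\big) \]
is a retraction of $B$ onto its boundary, which is impossible. Hence $t_*=0$ for some choice of the parameters. The corresponding solution is a regular slow pinch. By Eq.~\eqref{eq:P}, $\tau^{k+1/4}\leq\lambda\leq\tau^{k-1/4}$ for small $\tau$. Section \ref{sec:class} shows that $(R_k)$ holds.
\end{proof}

\begin{proposition}\label{prop:stab}
There exist $N$ and $\delta>0$ with the following property. For every $h\in C^\infty([0,2])$ with $\|h\|_{C^N}\leq\delta$ there is a number $y_0$ such that the characteristic data
\[ \beta=\arccot(y_0+s/\delta)+\delta\log\delta+h(s),\qquad r\sin\beta|_{s=0}=\delta,\qquad z|_{s=0}=0 \]
lead to a neck pinch with the rate $(R_1)$.
\end{proposition}

\begin{proof}
For $k=1$ we have $\gamma_1=1$, $q'=\delta\log\delta$, and $\lambda_0=\delta(1+d_0)$. We add $h(s/(1+d_0))$ to $\beta$ in Eq.~\eqref{eq:data}. The shooting argument needs uniform bounds for only finitely many derivatives, and these are unchanged if $N$ is large. The resulting data are the stated ones, dilated by the factor $1+d_0$.
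\end{proof}

\subsection{Rates of infinite order}

\begin{proposition}\label{prop:flat}
For every $\gamma>0$, the slow pinch with $\lambda(t)=\exp(-|t|^{-\gamma})$ and $|t_0|$ small is regular.
\end{proposition}

\begin{proof}
In the outer zone we use the coordinates $(t,r)$ and set $U_j:=\max\{|\partial_t^j\alpha|,|\partial_t^j\beta|\}$. It suffices to bound all $U_j$ on $u=t_0$, since the $r$-derivatives are then determined by Eq.~\eqref{eq:dr}.

We start in the inner zone. The field $D=\partial_u+\partial_v$ is tangent to the neck, where $D^j(\alpha,\beta,\log a,\log b,\log r)=O(\tau^{-C_j})$ for $j\geq1$. For each of these five functions, either the $u$-derivative or the $v$-derivative is $r^{-1}$ times a smooth function of the first four. Commuting with $D$ and using Gronwall's inequality, we get the same bounds throughout the inner zone. The equations then give polynomial bounds for all products of $D$, $Z$, and $\Zb$ as well. On $\Gamma$ we have
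\[ \partial_t=\frac{D-(D\log r)\,r\partial_r}{a+b},\qquad r\partial_r=\frac{Z-\Zb}{\cos\alpha+\cos\beta}, \]
and hence $U_j\leq\tau^{-C_j}$ there.

The right-hand sides in Eq.~\eqref{eq:dr} are $-(\alpha+\beta)/(2r)$ up to cubic terms. Along the respective rays, $\partial_t^j\alpha$ and $\partial_t^j\beta$ therefore have the derivative $-\partial_t^j(\alpha+\beta)/(2r)$, up to an error bounded by
\begin{equation}\label{eq:err}
C_j(U_0^2/r+U_0U_1)U_j+r^{-1}\mc P_j(U_1,\dots,U_{j-1}).
\end{equation}
Here $\mc P_j$ is a polynomial without constant term, and $\mc P_1=0$. As in Proposition \ref{prop:side}, the linear part does not increase $\sup U_j$.

On the triangle over $[-\tau-\tau^{\gamma+1},-\tau+\tau^{\gamma+1}]$, all values of $\lambda$ are comparable and $U_0\lesssim(\lambda/r)^{1/2}$. Thus
\[ \int\sup U_0^2\,\frac{dr}{r}\lesssim1,\qquad\int\sup U_0\,dr\lesssim\lambda^{\frac12},\qquad\int\frac{dr}{r}\lesssim\tau^{-\gamma}. \]
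A continuity argument for $j=1$, followed by induction, gives $U_j\leq\tau^{-C_j}$ with new constants. Interpolating in $t$ with the bound for $U_0$, we conclude that $U_j=O(r^\infty)$ on the curve $r=|t|^{\gamma+2}$.

Beyond this curve $|u|\lesssim r^{1/(\gamma+2)}$, and so $U_0=O(r^\infty)$ by Eq.~\eqref{eq:side}. We integrate the error \eqref{eq:err} from the curve. The same continuity argument and induction give $U_j=O(r^\infty)$ uniformly in this region.
\end{proof}

\subsection{Extension to a complete hypersurface}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Take a regular slow pinch from Proposition \ref{prop:finite} or \ref{prop:flat}. By Propositions \ref{prop:side} and \ref{prop:gap}, the quantities $\alpha$, $\beta$, $p$, and $z/r$ tend to zero along $v=0$ as $u\to0$. Let $\nu>0$ be small and choose $T_0$ close to $0$. The slice $t=T_0$ is smooth up to its endpoint on $v=0$, at a radius $r_1\simeq|T_0|$. On its outer part
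\[ p=-(\cos\alpha+\cos\beta)\,r\partial_r\beta-\tfrac12\sin\alpha-\tfrac32\sin\beta,\qquad\partial_rz=\tan\theta. \]
Since $\lambda(T_0)=o(r_1)$, we can extend $\alpha$ and $\beta$ smoothly to $r\geq r_1$ in such a way that $|\alpha|+|\beta|+|p|\leq\nu$, and that for $r\geq2r_1$ the data are those of the catenoid at rest with neck radius $\lambda(T_0)$.

Consider the region $v\geq0$, $T_0\leq t<0$. Incoming rays enter it through the slice, and outgoing rays enter it through the slice or through $v=0$. The proof of Lemma \ref{lem:mp} therefore applies and gives $|\omega|+|p|+|\beta|\lesssim\nu$. In particular $r$ increases along outgoing rays, so $r\gtrsim|t|$ and the solution is smooth for all $t<0$. By finite speed of propagation it agrees with the catenoid for large $r$, and hence Hypothesis \ref{hyp:A} holds. The normal velocity $\sin\omega$ is $O(\nu)$ for $v\geq0$. For $v\leq0$ it is as small as we like by Proposition \ref{prop:gap}.
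\end{proof}

\end{document}
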